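\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{facts}[thm]{Facts}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\ptp}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Amenable algebras of compact operators]{Amenable algebras of compact
operators on Banach spaces failing the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that amenability of the algebra $\K(X)$ of compact operators does not
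force the Banach space $X$ to have the approximation property. This answers a
question of Gr{\o}nb{\ae}k, Johnson and Willis from 1994. Our main results are:
(i) there are closed subspaces $X\subset\ell^p$, for every $1<p<\infty$ with
$p\neq2$, and $X\subset c_0$, which fail the approximation property although
$\K(X)$ is amenable, so that the compact-by-approximable algebra $\K(X)/\A(X)$
is a non-zero amenable radical algebra, (ii) a Banach space $Y$ is complemented
in some space $X$ with $\K(X)$ amenable if and only if $\K(Y)$ has a bounded
approximate identity, (iii) in that case $X$ can be chosen so that $\K(X)$ and
$\K(Y)$ have isomorphic lattices of closed ideals.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For Banach spaces $X$ and $Y$ we denote by $\LL(X,Y)$ the bounded operators
$X\to Y$, by $\K(X,Y)$ the compact ones, and by $\A(X,Y)$ the approximable
ones, that is, the norm limits of finite-rank operators. When $X=Y$ we write
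$\LL(X)$, $\K(X)$ and $\A(X)$. The compact-by-approximable algebra
\[
\mathfrak A_X=\K(X)/\A(X)
\]
is a radical Banach algebra, and it vanishes whenever $X$ has the approximation
property.

B.~E.~Johnson \cite{J72a} proved that $\K(\ell^p)$ is amenable for
$1<p<\infty$. Gr{\o}nb{\ae}k, Johnson and Willis \cite{GJW} extended this to
all spaces with a symmetrised form of the approximation property, which they
called property $(\mathbb A)$. In the last section of \cite{GJW} they turned to
the converse problem of what amenability of $\K(X)$ says about $X$. An amenable
algebra has a bounded approximate identity. For $\A(X)$ this means that $X^*$
has the bounded approximation property, but for $\K(X)$ it only provides
\emph{compact} approximations of the identity, see \cite{GW} and \cite{Sa}.
Willis \cite{W} showed that the existence of these does not imply the
approximation property. This leaves the following question from \cite{GJW}:
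\begin{equation}\label{question}
\textit{if $\K(X)$ is amenable, must $X$ have the approximation property?}
\end{equation}
It is equivalent to ask whether amenability of $\K(X)$ forces
$\mathfrak A_X=\{0\}$. A counterexample therefore produces a non-zero amenable
radical Banach algebra. No such algebra was known at the time, and the examples
found later by Runde \cite{Ru} and Read \cite{Re} arise in other ways. Blanco
and Gr{\o}nb{\ae}k \cite{BG} gave a criterion for the amenability of $\A(X)$,
which can only be met by spaces having the approximation property. As far as we
know, \eqref{question} has remained open. We answer it in the negative. In fact
we show that, among the properties which pass to complemented subspaces,
amenability of $\K(X)$ implies nothing beyond the bounded approximate identity.

\smallskip

Our starting point is the work of Tylli and Wirzenius \cite{TW1}, \cite{TW2} on
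the algebras $\mathfrak A_X$. In \cite[Theorem 2.8]{TW2} they factor a compact
non-approximable operator again and again through subspaces of $\ell^p$, and
collect the intermediate spaces in one direct sum $X$. The factors become
shift-like operators on $X$, whose products are then played against the
radicality of $\mathfrak A_X$. We develop both halves of this idea.

In Section \ref{factor} the chain of factorisations is made continuous. Averages
of the resulting shifts, taken as in \cite{W}, form an approximate identity. This
gives closed subspaces $Y\subset\ell^p$ and $Y\subset c_0$ without the
approximation property for which $\K(Y)$ has a bounded approximate identity
(Corollary \ref{seed}).

\smallskip

Section \ref{groups} contains the main new steps. Radicality, which looks like
an obstacle to amenability, is used there to produce approximate diagonals. It
implies that finitely many compact operators on an arbitrary Banach space $Z$,
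once extended by zero to a large power $Z^n$, lie close to the linear span of a
finite group of operators (Proposition \ref{finite}). A further enlargement of
the space replaces this group by a finite group of isometries (Proposition
\ref{sym}).

\smallskip

In Section \ref{amen} we assemble the enlarged spaces in a direct sum. We obtain
the characterisation of the complemented subspaces of spaces with amenable
$\K(X)$ (Corollary \ref{char}), and counterexamples to \eqref{question} inside
$c_0$ and inside $\ell^p$ for all $1<p<\infty$, $p\ne2$ (Theorem \ref{main}). In
Section \ref{final} we give a counterexample with the least possible amenability
constant, describe the closed ideals of our algebras, and state two problems.

\medskip

\textit{Preliminaries.} The scalar field $\mathbb K$ may be $\mathbb R$ or
$\mathbb C$. A Banach space has the approximation property (A.P.) if its
identity operator is a limit of finite-rank operators uniformly on compact sets.
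Our general references are \cite{LT} for Banach spaces and \cite{D} for Banach
algebras. For $1<p<\infty$ the symbol $(\oplus_\gamma X_\gamma)_p$ stands for
the $\ell^p$-sum, and for $p=\infty$ it always stands for the
\emph{$c_0$-sum}. The sum of $n$ copies of $Z$ is denoted by $\ell^p_n(Z)$ and is
identified with $\mathbb K^n\otimes Z$.

Let $\mathcal B$ be a Banach algebra. The projective tensor product
$\mathcal B\ptp\mathcal B$ is a bimodule under $a\cdot(x\otimes y)=ax\otimes y$
and $(x\otimes y)\cdot a=x\otimes ya$, and we put $\pi(x\otimes y)=xy$. Call
$d\in\mathcal B\ptp\mathcal B$ an \emph{$\varepsilon$-diagonal} for a set
$\mathcal T\subset\mathcal B$ if
\[
\Vert a\cdot d-d\cdot a\Vert\le\varepsilon\quad\textrm{and}\quad
\Vert\pi(d)a-a\Vert\le\varepsilon\quad\textrm{for all }a\in\mathcal T.
\]
By \cite{J72b}, $\mathcal B$ is \emph{amenable} precisely when there is
$C<\infty$ such that every finite subset of $\mathcal B$ has an
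$\varepsilon$-diagonal of norm at most $C$ for every $\varepsilon>0$. We take
this as the definition. It suffices to test finite subsets of a dense set. If
the tensors can be chosen symmetric, that is, invariant under
$x\otimes y\mapsto y\otimes x$, then $\mathcal B$ is \emph{symmetrically
amenable} \cite{J96}. Both properties pass to quotients, and the elements
$\pi(d)$ form a bounded two-sided approximate identity. If $\theta$ is a
homomorphism on $\mathcal B$ with $\Vert\theta\Vert\le K$, where $K\ge1$, then
$\theta\otimes\theta$ takes an $\varepsilon$-diagonal for $\mathcal T$ to a
$K^2\varepsilon$-diagonal for $\theta(\mathcal T)$, and it preserves symmetry.

A bounded net $(u_\lambda)\subset\K(Z)$ is a two-sided approximate identity of
$\K(Z)$ if and only if
\begin{equation}\label{ai}
\Vert u_\lambda z-z\Vert\to0\quad\textrm{and}\quad
\Vert u_\lambda^*z^*-z^*\Vert\to0\quad\textrm{for all }z\in Z,\ z^*\in Z^*.
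\end{equation}
Necessity is seen on rank-one operators. For sufficiency use Schauder's theorem
and the fact that the convergence in \eqref{ai} is uniform on compact sets. By
the Hahn--Banach theorem, condition \eqref{ai} for a net of bounded operators
passes to their restrictions to a common invariant closed subspace. For $c\ge1$
we let $\mathsf B_c$ be the class of Banach spaces $Z$ such that $\K(Z)$ has a
two-sided approximate identity bounded by $c$. By rescaling it is enough to have
$\limsup_\lambda\Vert u_\lambda\Vert\le c$. It follows from \eqref{ai} that
$\mathsf B_c$ is closed under finite $\ell^p$-sums.

\section{Compact factorisation and approximate identities}\label{factor}

In this section we produce the spaces from which the construction will start.
We need two classical results.

\begin{facts}\label{facts}
(i) For $1<q<\infty$ and $q\neq2$ there is a closed subspace $M\subset\ell^q$
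without the A.P.

(ii) A Banach space $M$ has the A.P. if and only if $\K(E,M)=\A(E,M)$ for every
Banach space $E$.
\end{facts}

For (i) see Davie \cite{Da} when $q>2$ and Szankowski \cite{Sz} when $q<2$. Part
(ii) is due to Grothendieck, see \cite[Theorem 1.e.4]{LT}.

\smallskip

By results of Figiel \cite{F} and Bachelis \cite{B}, a compact operator into a
subspace of $\ell^q$ factors compactly through a subspace of $\ell^q$. We show
that the intermediate space can be given a bounded approximate identity. Step 1
below is a continuous form of the iteration in \cite[Theorem 2.8]{TW2}. Step 2
adapts the averaging of shifts from \cite{W}, and Step 3 is an interpolation in
the spirit of \cite{DFJP}.

\begin{thm}\label{fact}
Let $1<q<\infty$, let $M\subset\ell^q$ be a closed subspace, and let
$T\in\K(E,M)$. Suppose that $p=q$ or $p=\infty$. Then $T$ is the product of
compact operators $E\to Y$ and $Y\to M$ for some $Y\in\mathsf B_1$, where

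(i) for $p=q$ the space $Y$ embeds isomorphically into $\ell^q$, and
isometrically into an $L^q$-space,

(ii) for $p=\infty$ the space $Y$ embeds isomorphically into $c_0$.
\end{thm}

\begin{proof}
\textit{Step 1.} Let $P_k$ be the projection of $\ell^q$ onto the first $k$
coordinates. Choose $k_1<k_2<\ldots$ with $\Vert(I-P_{k_j})T\Vert\le2^{-j}$. Then
\[
T_0=T+\sum_{j=1}^\infty(I-P_{k_j})T
\]
is a compact operator $E\to\ell^q$. Put $w_k=1+\#\{j:k_j<k\}$, so that
$1\le w_k\to\infty$. For $s\ge0$ let $\Delta^s$ be the diagonal operator on
$\ell^q$ with entries $w_k^{-s}$. These operators form a strongly continuous
semigroup of contractions, and $T=\Delta^1T_0$. The subspaces
$M_t=\overline{\Delta^tT_0(E)}$ satisfy $\Delta^sM_t\subset M_{s+t}$ and
$M_1\subset M$. Define
\[
Y_0=\{\varphi\in L^q([0,1],\ell^q):\varphi(t)\in M_t\textrm{ for a.e. }t\}.
\]
This is a closed subspace, since a norm convergent sequence has an a.e.
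convergent subsequence. Define $A:E\to Y_0$ and $B:Y_0\to M$ by
\[
(Ax)(t)=\Delta^tT_0x,\qquad B\varphi=\int_0^1\Delta^{1-t}\varphi(t)\,dt.
\]
Then $B$ is bounded, $A$ is compact because $T_0$ is, and $BA=T$.

\smallskip

\textit{Step 2.} Extend functions by zero outside $[0,1]$, and put
$(U_s\varphi)(t)=\Delta^s\varphi(t-s)$ for $0\le t\le1$. The $U_s$ form a
strongly continuous semigroup of contractions on $L^q([0,1],\ell^q)$ which
leaves $Y_0$ invariant. The adjoint semigroup is given by
$(U_s^*\psi)(t)=\Delta^s\psi(t+s)$, and it is also strongly continuous. Hence
the operators
\[
K_h\varphi=\frac1h\int_0^hU_s\varphi\,ds,\qquad 0<h<1,
\]
are commuting contractions which leave $Y_0$ invariant and satisfy \eqref{ai} as
$h\to0$.

Each $K_h$ is compact. Indeed, identify $L^q([0,1],\ell^q)$ with
$(\oplus_kL^q[0,1])_q$. On the $k$th summand $K_h$ acts by convolution with the
integrable function $h^{-1}w_k^{-s}\chi_{[0,h]}(s)$. This is a compact operator
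on $L^q[0,1]$ of norm at most $h^{-1}\int_0^hw_k^{-s}\,ds$, and these bounds
tend to $0$ as $k\to\infty$.

\smallskip

\textit{Step 3.} Put $u_0=0$. By compactness we can choose inductively
$h_n\downarrow0$ so that the operators $u_n=K_{h_n}|_{Y_0}$ satisfy
\begin{equation}\label{fast}
\Vert(I-u_n)A\Vert\le4^{-n}\quad\textrm{and}\quad
\Vert(I-u_n)u_m\Vert\le4^{-n}\qquad(0\le m<n).
\end{equation}
Let $L_n=2^n(I-u_n)$ for $n\ge0$, and let $Y$ consist of those $y\in Y_0$ for
which
\[
Ly=(L_ny)_{n\ge0}\in(\oplus_{n\ge0}Y_0)_p,
\]
with the norm $\Vert y\Vert_Y=\Vert Ly\Vert$. Since $L_0=I$, the range $L(Y)$ is
closed and $Y$ is a Banach space. The inclusion $i:Y\to Y_0$ satisfies
$\Vert i-u_ni\Vert\le2^{-n}$, so it is compact. By \eqref{fast} the coordinates
of $LA$, and those of each $Lu_m$, are compact operators with summable norms.
Thus $A:E\to Y$ and $u_m:Y_0\to Y$ are compact. In particular, $T=(Bi)A$ is a
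compact factorisation through $Y$.

Since $u_m$ commutes with every $L_n$, we have $Lu_m=\widetilde u_mL$ on $Y$,
where $\widetilde u_m$ acts as $u_m$ in each coordinate. Finitely supported
vectors are dense both in $(\oplus_nY_0)_p$ and in its dual, so the contractions
$\widetilde u_m$ satisfy \eqref{ai}. Restricting to $L(Y)$, we see that the $u_m$
are compact contractions on $Y$ which satisfy \eqref{ai}. Hence
$Y\in\mathsf B_1$.

It remains to embed $Y$. Since $L_ni:Y\to Y_0$ is compact, there are
$m_n\in\mathbb N$ and a contraction $E_n:Y_0\to\ell^p_{m_n}$ such that
\[
\Vert E_nL_ny\Vert\ge\Vert L_ny\Vert-2^{-n-2}\Vert y\Vert_Y,\qquad y\in Y.
\]
For $p=q$ take a suitable finite-rank averaging projection of
$L^q([0,1]\times\mathbb N)$. For $p=\infty$ take as coordinates of $E_n$ finitely
many functionals in $B_{Y_0^*}$ whose images form a $2^{-n-2}$-net in
$(L_ni)^*B_{Y_0^*}$. The map $y\mapsto(E_nL_ny)_n$ is a contraction into
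$(\oplus_n\ell^p_{m_n})_p$, and it is bounded below by $1/2$. Finally, for $p=q$
the map $L$ is an isometry into an $L^q$-space.
\end{proof}

\begin{cor}\label{seed}
Let $1<p<\infty$ and $p\neq2$. There is a space $Y\in\mathsf B_1$ without the
A.P. which embeds isomorphically into $\ell^p$ and isometrically into an
$L^p$-space. There is also a space $Y\in\mathsf B_1$ without the A.P. which
embeds isomorphically into $c_0$. In both cases $\mathfrak A_Y\neq\{0\}$.
\end{cor}

\begin{proof}
Facts \ref{facts} provide $M\subset\ell^p$ and $T\in\K(E,M)\setminus\A(E,M)$.
Apply Theorem \ref{fact}. The first factor $E\to Y$ is compact and cannot be
approximable, so $Y$ fails the A.P. If $\K(Y)=\A(Y)$, then $\K(Y)$ would have a
bounded approximate identity of finite-rank operators, and $Y$ would have the
A.P. by \eqref{ai}.
\end{proof}

\section{Compact operators and finite groups of isometries}\label{groups}

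The approximate diagonals in \cite{GJW} are averages of $g\otimes g^{-1}$ over
uniformly bounded finite groups which act on finite-dimensional complemented
subspaces. This is not available without the A.P. We will use finite groups of
operators of infinite rank instead, and only afterwards multiply by a compact
operator. Throughout this section $1<p\le\infty$ and $p\neq2$.

\smallskip

For $S\in\LL(Z)$ write $|S|=\dist(S,\A(Z))$. This is a submultiplicative
seminorm with $|S|\le\Vert S\Vert$. If $\alpha=i_1\ldots i_l$ is a word in the
letters $1,\ldots,r$, then $\ell(\alpha)=l$ is its length and
$T_\alpha=T_{i_1}\cdots T_{i_l}$, with $T_\emptyset=I$. We first record that
finite subsets of $\mathfrak A_Z$ have joint spectral radius zero. This strong
form of radicality belongs to the theory of Shulman and Turovskii, see
\cite{ST}, and it has a short direct proof.

\begin{lma}\label{jsr}
Let $T_1,\ldots,T_r\in\K(Z)$ and $\delta>0$. Then
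$C_\delta=\sum_\alpha\delta^{-\ell(\alpha)}|T_\alpha|<\infty$, where the sum runs
over all words.
\end{lma}

\begin{proof}
Put $\eta=\delta/(2r)$. By compactness there is a subspace $E\subset Z$ of
finite dimension $m$ such that $T_iB_Z\subset E+\eta B_Z$ for all $i$. Define
$E_\emptyset=\{0\}$ and $E_{i\alpha}=E+T_iE_\alpha$. Induction on
$l=\ell(\alpha)$ gives
\[
T_\alpha B_Z\subset E_\alpha+\eta^lB_Z,\qquad\dim E_\alpha\le ml.
\]
By Auerbach's lemma there is a projection $P$ onto $E_\alpha$ with
$\Vert P\Vert\le ml$. Hence
$|T_\alpha|\le\Vert(I-P)T_\alpha\Vert\le(1+ml)\eta^l$. There are $r^l$ words of
length $l$, so $C_\delta\le\sum_{l\ge0}(1+ml)2^{-l}$.
\end{proof}

The similarity in the next proof is modelled on Rota's shift model \cite{Ro} and
its version for several operators \cite{Po}. Slowly decreasing weights occur in a
related way in Anderson's work on commutators \cite{An}. The point here is that
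the inverse of the similarity only has to be controlled modulo the approximable
operators.

\begin{prop}\label{finite}
Let $Z$ be any Banach space, $T_1,\ldots,T_r\in\K(Z)$ and $\varepsilon>0$. There
are $n\in\mathbb N$ and a finite group $G_0$ of invertible operators on
$W=\ell^p_n(Z)$ such that

(i) $\dist(T_i\oplus0\oplus\cdots\oplus0,\ \spn G_0)<\varepsilon$ for
$i=1,\ldots,r$,

(ii) every element of $G_0$ has the form $a\otimes I_Z+K$, where $a$ is a scalar
matrix and $K\in\K(W)$.
\end{prop}

\begin{proof}
Put $\delta=\varepsilon/2$, and use Lemma \ref{jsr} to fix $k\in\mathbb N$ with
$k^{-1}C_\delta\sum_j\Vert T_j\Vert<\varepsilon/2$. Let $n$ be the number of
words of length at most $k$. Index the unit vectors $e_\alpha$ of $\mathbb K^n$
by these words, with the empty word first, and let $\rho$ be the coordinate
projection onto $e_\emptyset$. Thus
$T_i\oplus0\oplus\cdots\oplus0=\rho\otimes T_i$. Define scalar matrices by
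\[
a_ie_\alpha=\Big(1-\frac{\ell(\alpha)}k\Big)e_{i\alpha},\qquad
b_je_{\beta j}=e_\beta,\qquad m_{ij}e_{\beta j}=e_{i\beta}.
\]
Here $a_ie_\alpha=0$ if $\ell(\alpha)=k$, and $b_je_\alpha=m_{ij}e_\alpha=0$ if
$\alpha$ does not end with the letter $j$. Each of these matrices has at most one
non-zero entry in every row and column, of modulus at most $1$. So does any
product $a$ of them, and therefore $\Vert a\otimes S\Vert\le\Vert S\Vert$ and
$|a\otimes S|\le|S|$ for $S\in\LL(Z)$.

We claim that
\begin{equation}\label{comm}
b_ja_i-a_ib_j=\delta_{ij}\,\rho-\frac1k\,m_{ij},
\end{equation}
where $\delta_{ij}$ is the Kronecker symbol. Both sides send $e_\emptyset$ to
$\delta_{ij}e_\emptyset$, and both vanish on $e_\alpha$ if $\alpha$ is non-empty
and does not end with $j$. If $\alpha=\beta j$ has length $l$, where
$1\le l\le k$, then the left side sends $e_\alpha$ to
\[
\Big(1-\frac lk\Big)e_{i\beta}-\Big(1-\frac{l-1}k\Big)e_{i\beta}
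=-\frac1k\,e_{i\beta}.
\]
This proves \eqref{comm}.

Consider the following operators on $W$:
\[
A_i=\delta\,a_i\otimes I_Z,\qquad N=\delta^{-1}\sum_{j=1}^rb_j\otimes T_j,
\qquad\Omega=I-N.
\]
The operator $N$ is compact and $N^{k+1}=0$. Hence $\Omega$ is invertible, and
\[
\Omega^{-1}=\sum_{\ell(\alpha)\le k}\delta^{-\ell(\alpha)}\,
b_\alpha\otimes T_\alpha,\qquad\textrm{so that}\quad|\Omega^{-1}|\le C_\delta.
\]
By \eqref{comm},
\[
A_i\Omega-\Omega A_i=NA_i-A_iN
=\rho\otimes T_i-\frac1k\sum_jm_{ij}\otimes T_j.
\]
Since $b_j\rho=0$ for all $j$, we have
$\Omega^{-1}(\rho\otimes T_i)=\rho\otimes T_i$. Multiplying by $\Omega^{-1}$ on
the left gives
\[
\Omega^{-1}A_i\Omega-\rho\otimes T_i
=A_i-\frac1k\,\Omega^{-1}\sum_jm_{ij}\otimes T_j.
\]
The seminorm $|\cdot|$ of the right side is at most
$\delta+k^{-1}C_\delta\sum_j\Vert T_j\Vert<\varepsilon$. Conjugation by $\Omega$
is a bijection of the finite-rank operators, so there are finite-rank operators
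$R_i$ on $W$ with
\begin{equation}\label{close}
\Vert\Omega^{-1}(A_i+R_i)\Omega-\rho\otimes T_i\Vert<\varepsilon,
\qquad i=1,\ldots,r.
\end{equation}

Choose a finite-rank projection $P$ on $Z$ such that $PSP=S$ for each of the
finitely many matrix entries $S$ of $R_1,\ldots,R_r$. To do so, let $E$ be the
sum of the ranges of these entries. Take for $\ker P$ a closed
finite-codimensional subspace of their common kernel which meets $E$ only in
$0$, and for $PZ$ a complement of it that contains $E$. With respect to the
decomposition
\[
W=(\mathbb K^n\otimes PZ)\oplus(\mathbb K^n\otimes\ker P)
\]
every $A_i+R_i$ belongs to the algebra
\[
\mathcal M=\LL(\mathbb K^n\otimes PZ)\oplus
\big(\LL(\mathbb K^n)\otimes I_{\ker P}\big).
\]
Fix a basis of the finite-dimensional space $\mathbb K^n\otimes PZ$. Let $G_1$ be
the finite group of all operators $g_1\oplus(g_2\otimes I_{\ker P})$, where $g_1$
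and $g_2$ are signed permutation matrices. Such matrices span the full matrix
algebras, and the signs of $g_1$ and $g_2$ can be changed independently. Hence
$\spn G_1=\mathcal M$, and $G_0=\Omega^{-1}G_1\Omega$ satisfies (i) by
\eqref{close}. It satisfies (ii) because $g_1\oplus(g_2\otimes I_{\ker P})$
differs from $g_2\otimes I_Z$ by a finite-rank operator, while $\Omega-I$ and
$\Omega^{-1}-I$ are compact.
\end{proof}

\begin{remark}
The error in (i) cannot be removed. The algebra $\spn G_0$ is finite-dimensional
and semisimple, so the ideal of its compact elements is generated by an
idempotent, and hence consists of finite-rank operators.
\end{remark}

We have no control over the norms of the elements of $G_0$. The usual remedy,
which is to combine the norms $w\mapsto\Vert f^{-1}w\Vert$ for $f\in G_0$, would
distort $W$ badly. We therefore attach these norms to different bases of an
auxiliary space. On a suitable copy of $W$ all but one of them are then
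negligible. This is the step that requires $p\neq2$.

\begin{prop}\label{sym}
Let $G_0$ be a finite group of invertible operators on a Banach space $W$, and
let $\varepsilon>0$. There are a finite-dimensional space $H$, a norm on
$V=H\otimes W$, operators $J:W\to V$ and $Q:V\to W$, and a finite group $G$ of
surjective isometries of $V$, such that

(i) $V$ is isometric to a closed subspace of some $\ell^p_m(W)$, and the choice
of a basis in $H$ identifies $V$ isomorphically with $W^{\dim H}$,

(ii) $QJ=I_W$, $\Vert Q\Vert\le1$ and $\Vert J\Vert\le1+\varepsilon$,

(iii) $JSQ\in\spn G$ for every $S\in\spn G_0$,

(iv) $\Vert I_H\otimes u\Vert\le\max_{f\in G_0}\Vert f^{-1}uf\Vert$ for every
$u\in\LL(W)$.
\end{prop}

\begin{proof}
Choose $h=2^k$ so large that $\kappa=h^{|1/p-1/2|}$ satisfies
\begin{equation}\label{kappa}
\kappa^{-2}\sum_{f\in G_0}\Vert f^{-1}\Vert\le\varepsilon.
\end{equation}
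Let $H_0$ be the space with the standard basis $(e_x)_{x\in\mathbb Z_2^k}$. It
also has the Walsh basis $(\omega_y)_{y\in\mathbb Z_2^k}$, where
\[
\omega_y=h^{-1/2}\sum_x(-1)^{x\cdot y}e_x,\qquad
e_x=h^{-1/2}\sum_y(-1)^{x\cdot y}\omega_y.
\]
For $s,t\in\mathbb Z_2^k$ define $\tau_{s,t}e_x=(-1)^{t\cdot x}e_{x+s}$. Then
$\tau_{s,t}\omega_y=(-1)^{s\cdot(y+t)}\omega_{y+t}$. The operators
$\pm\tau_{s,t}$ thus form a finite group which permutes each of the two bases up
to signs. They span $\LL(H_0)$, because the $\tau_{0,t}$ span the diagonal
operators and the $\tau_{s,0}$ act transitively on the standard basis.

Let $H=\bigotimes_{f\in G_0}H_0$, and let $\Pi$ be the finite group of all tensor
products of the operators $\pm\tau_{s,t}$. Then $\spn\Pi=\LL(H)$. For $f\in G_0$
let $\mathcal E_f$ be the product basis of $H$ which uses the Walsh basis in the
factor indexed by $f$ and the standard basis in all other factors. The group
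$\Pi$ permutes each $\mathcal E_f$ up to signs. For $g\in G_0$ let
$\sigma_g\in\LL(H)$ move the factor indexed by $f$ to the place $gf$, for every
$f$. Then
\[
\sigma_g\sigma_{g'}=\sigma_{gg'},\qquad\sigma_g\Pi\sigma_g^{-1}=\Pi,\qquad
\sigma_g\mathcal E_f=\mathcal E_{gf}.
\]

Given $v\in V$ and $f\in G_0$, expand $v=\sum_{b\in\mathcal E_f}b\otimes w_b$ and
put
\[
N_f(v)=\Big(\sum_{b\in\mathcal E_f}\Vert f^{-1}w_b\Vert^p\Big)^{1/p},\qquad
\Vert v\Vert=\Big(\sum_{f\in G_0}N_f(v)^p\Big)^{1/p},
\]
with maxima for $p=\infty$. Property (i) is immediate, and (iv) follows from
$f^{-1}uw_b=(f^{-1}uf)f^{-1}w_b$. The set
\[
G=\{\tau\sigma_g\otimes g:\tau\in\Pi,\ g\in G_0\}
\]
is a finite group. It consists of isometries, since
\[
N_f((\tau\otimes I_W)v)=N_f(v)\quad\textrm{and}\quad
N_{gf}((\sigma_g\otimes g)v)=N_f(v).
\]
For fixed $g$ the operators $\tau\sigma_g$ span $\LL(H)$, and therefore
\begin{equation}\label{span}
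\spn G=\LL(H)\otimes\spn G_0.
\end{equation}

It remains to define $J$ and $Q$. Let $\Vert\cdot\Vert_e$ and
$\Vert\cdot\Vert_\omega$ be the $\ell^p$-norms of the coefficients in the two
bases of $H_0$. The ratio $\Vert\cdot\Vert_\omega/\Vert\cdot\Vert_e$ equals
$h^{1/p-1/2}$ at $e_0$ and $h^{1/2-1/p}$ at $\omega_0$. Taking multiples of these
two vectors in the appropriate order, we find $\xi,\eta\in H_0$ with
\[
\Vert\xi\Vert_\omega=\Vert\eta\Vert_e=1,\qquad
\Vert\xi\Vert_e=\Vert\eta\Vert_\omega=\kappa^{-1}.
\]
Let $\zeta\in H$ be the elementary tensor with $\xi$ in the factor indexed by the
unit $I\in G_0$ and with $\eta$ in all other factors. The $\ell^p$-norm of the
coefficients is multiplicative on elementary tensors. Hence the coefficients of
$\zeta$ have $\ell^p$-norm $1$ in the basis $\mathcal E_I$, and $\ell^p$-norm
$\kappa^{-2}$ in the basis $\mathcal E_f$ for $f\neq I$. Pick a linear functional
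$\phi$ on $H$ such that $\phi(\zeta)=1$ and $(\phi(b))_{b\in\mathcal E_I}$ has
norm $1$ in $\ell^{p'}$, where $1/p+1/p'=1$. Put
\[
Jw=\zeta\otimes w,\qquad Q=\phi\otimes I_W.
\]
Then $QJ=I_W$, and H\"older's inequality gives
$\Vert Qv\Vert\le N_I(v)\le\Vert v\Vert$. Moreover $N_I(Jw)=\Vert w\Vert$ and
$N_f(Jw)=\kappa^{-2}\Vert f^{-1}w\Vert$ for $f\neq I$, so that
$\Vert J\Vert\le1+\varepsilon$ by \eqref{kappa}. Finally,
$JSQ=(\phi(\cdot)\zeta)\otimes S$, and (iii) follows from \eqref{span}.
\end{proof}

We now combine the two propositions. It is essential for the iteration that the
bound of the approximate identity does not grow.

\begin{thm}\label{step}
Let $Z\in\mathsf B_c$, let $\mathcal T\subset\K(Z)$ be a finite non-empty set,
and let $0<\varepsilon\le1$. There are a space $V\in\mathsf B_c$ and operators
$J:Z\to V$ and $Q:V\to Z$ such that

(i) $V$ is isometric to a closed subspace of some $\ell^p_m(Z)$, and isomorphic
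to a finite power of $Z$,

(ii) $QJ=I_Z$, $\Vert Q\Vert\le1$ and $\Vert J\Vert\le1+\varepsilon$,

(iii) the set $\{JTQ:T\in\mathcal T\}$ has a symmetric $\varepsilon$-diagonal
$d\in\K(V)\ptp\K(V)$ with $\Vert d\Vert\le c^2$.
\end{thm}

\begin{proof}
Apply Proposition \ref{finite} to $\mathcal T$ with the tolerance
$\varepsilon/(4c^2)$, obtaining $W=\ell^p_n(Z)$ and $G_0$. Then apply Proposition
\ref{sym} to $W$, $G_0$ and $\varepsilon$, obtaining $V$ and $G$. Compose the two
operators given there with the inclusion of, and the projection onto, the first
coordinate of $W$. This gives $J$ and $Q$ such that (i) and (ii) hold, and
\begin{equation}\label{near}
\dist(JTQ,\spn G)\le\frac{\varepsilon}{2c^2},\qquad T\in\mathcal T.
\end{equation}

We check that $V\in\mathsf B_c$. Let $(u_\lambda)$ be an approximate identity of
$\K(Z)$ bounded by $c$. By \eqref{ai}, the operators
$\widetilde u_\lambda=I_{\mathbb K^n}\otimes u_\lambda$ form an approximate
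identity of $\K(W)$ bounded by $c$, and the operators
$v_\lambda=I_H\otimes\widetilde u_\lambda$ form a bounded approximate identity of
$\K(V)$. Write $f\in G_0$ as $a\otimes I_Z+K$ with $K$ compact. Then
\[
\Vert\widetilde u_\lambda f-f\widetilde u_\lambda\Vert
=\Vert\widetilde u_\lambda K-K\widetilde u_\lambda\Vert\to0,
\]
so that $\Vert f^{-1}\widetilde u_\lambda f-\widetilde u_\lambda\Vert\to0$.
Proposition \ref{sym}.(iv) now gives
$\limsup_\lambda\Vert v_\lambda\Vert\le c$, as required.

After rescaling we may assume that $\Vert v_\lambda\Vert\le c$. The averages
$(\#G)^{-1}\sum_{g\in G}gv_\lambda g^{-1}$ again form an approximate identity
bounded by $c$, and they commute with $G$. Let $v$ be one of them for which
$\Vert v^2JTQ-JTQ\Vert\le\varepsilon$ for all $T\in\mathcal T$, and put
\[
d=\frac1{\#G}\sum_{g\in G}gv\otimes g^{-1}v\in\K(V)\ptp\K(V).
\]
This tensor is symmetric, $\Vert d\Vert\le c^2$ and $\pi(d)=v^2$. Note that
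$\K(V)\ptp\K(V)$ is a contractive $\LL(V)$-bimodule. For $g_0\in G$ the
substitution $g\mapsto g_0^{-1}g$ shows that $g_0\cdot d=d\cdot g_0$. Hence
$S\cdot d=d\cdot S$ for all $S\in\spn G$, and \eqref{near} yields
\[
\Vert JTQ\cdot d-d\cdot JTQ\Vert\le2\Vert d\Vert\dist(JTQ,\spn G)
\le\varepsilon,\qquad T\in\mathcal T.\qedhere
\]
\end{proof}

\section{Amenability of $\K(X)$ and of $\mathfrak A_X$}\label{amen}

In this section we form a direct sum which contains, together with each of its
finite subsums, sufficiently many of the enlargements from Theorem \ref{step}.
The scheme resembles the definition of W.~B.~Johnson's universal spaces $C_p$ in
\cite{WJ}.

\begin{thm}\label{embed}
Let $1<p\le\infty$ and $p\neq2$. Let $Y\neq\{0\}$ be a Banach space such that
$\K(Y)$ has a bounded approximate identity. There is a space
\[
X=\big(\oplus_{\gamma\in\Gamma}X_\gamma\big)_p
\]
for which $\K(X)$ is symmetrically amenable, and such that

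(i) $X_0=Y$ for a distinguished index $0\in\Gamma$,

(ii) each $X_\gamma$ is isometric to a closed subspace of some $\ell^p_m(Y)$, and
isomorphic to a finite power of $Y$.

\noindent If $Y^*$ is separable, then $\Gamma$ can be taken countable.
\end{thm}

\begin{proof}
Fix $c$ with $Y\in\mathsf B_c$. We construct sets
$\Gamma_0\subset\Gamma_1\subset\ldots$ and spaces $X_\gamma\in\mathsf B_c$
satisfying (ii), starting from $\Gamma_0=\{0\}$ and $X_0=Y$. Suppose that the
spaces indexed by $\Gamma_n$ have been defined. For each finite non-empty
$\Lambda\subset\Gamma_n$ the space
$X_\Lambda=(\oplus_{\gamma\in\Lambda}X_\gamma)_p$ belongs to $\mathsf B_c$. Fix a
dense subset $D_\Lambda$ of $\K(X_\Lambda)$. For every such $\Lambda$, every
finite non-empty $\mathcal T\subset D_\Lambda$ and every $j\in\mathbb N$, adjoin
a new index $\gamma=(n,\Lambda,\mathcal T,j)$. Let $X_\gamma$ be the space $V$
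that Theorem \ref{step} gives for $X_\Lambda$, $\mathcal T$ and
$\varepsilon=1/j$. It belongs to $\mathsf B_c$ and satisfies (ii). This defines
$\Gamma_{n+1}$, and we put $\Gamma=\bigcup_n\Gamma_n$.

If $Y^*$ is separable, then so is each $X_\Lambda^*$. The space $\K(X_\Lambda)$
then embeds into the separable space
$\K(X_\Lambda,C[0,1])=C([0,1],X_\Lambda^*)$. In this case the sets $D_\Lambda$,
and with them $\Gamma$, can be taken countable.

Let $\iota_\Lambda:X_\Lambda\to X$ and $P_\Lambda:X\to X_\Lambda$ be the natural
maps, and write $\iota_\gamma$ and $P_\gamma$ when $\Lambda=\{\gamma\}$. The
projections $\iota_\Lambda P_\Lambda$ satisfy \eqref{ai} along the finite subsets
of $\Gamma$. Consequently
\begin{equation}\label{corner}
\Vert S-\iota_\Lambda P_\Lambda S\iota_\Lambda P_\Lambda\Vert\to0
\quad\textrm{for every }S\in\K(X),
\end{equation}
as in the proof of \cite[Lemma 4.6]{TW2}. Every finite subset of $\K(X)$ is
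therefore arbitrarily close to a set $\iota_\Lambda\mathcal TP_\Lambda$, where
$\mathcal T\subset D_\Lambda$ is finite. It is enough to find symmetric
$\varepsilon$-diagonals for these sets, with a norm bound that depends only on
$c$.

Fix $\Lambda\subset\Gamma_n$, $\mathcal T$ and $j$. Let
$\gamma=(n,\Lambda,\mathcal T,j)$, so that $\gamma\notin\Lambda$, and let
$V=X_\gamma$, $J$, $Q$ and $d$ be the objects from Theorem \ref{step}. The tensor
$d$ is adapted to the copy $J(X_\Lambda)$ of $X_\Lambda$, and we move this copy
back to its original position. The operator $R=I_V-JQ$ is a projection with
$RJ=0$, $QR=0$ and $\Vert R\Vert\le3$. Define
\[
U=\iota_\Lambda Q+\iota_\gamma R:V\to X,\qquad
U'=JP_\Lambda+RP_\gamma:X\to V.
\]
Then $\Vert U\Vert\le4$, $\Vert U'\Vert\le5$, and
\[
U'U=JQ+R=I_V,\qquad UJ=\iota_\Lambda,\qquad QU'=P_\Lambda.
\]
Hence $\theta(S)=USU'$ is a homomorphism $\K(V)\to\K(X)$ of norm at most $20$,
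and $\theta(JTQ)=\iota_\Lambda TP_\Lambda$ for $T\in\mathcal T$. It follows that
$(\theta\otimes\theta)d$ is a symmetric $(400/j)$-diagonal for
$\iota_\Lambda\mathcal TP_\Lambda$ of norm at most $400c^2$. Since $j$ is
arbitrary, the proof is complete.
\end{proof}

The hypothesis on $Y$ is also necessary, so we obtain the following
characterisation.

\begin{cor}\label{char}
The following conditions on a Banach space $Y$ are equivalent:

(i) $\K(Y)$ has a bounded approximate identity,

(ii) $Y$ is isomorphic to a complemented subspace of a space $X$ for which
$\K(X)$ is amenable,

(iii) $Y$ is isometric to a $1$-complemented subspace of a space $X$ for which
$\K(X)$ is symmetrically amenable.
\end{cor}

\begin{proof}
We may assume that $Y\ne\{0\}$. Theorem \ref{embed} shows that (i) implies (iii),
which trivially implies (ii). Assume (ii), and choose $J:Y\to X$ and $Q:X\to Y$
with $QJ=I_Y$. The amenable algebra $\K(X)$ has a bounded approximate identity
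$(u_\lambda)$. The bounded net $(Qu_\lambda J)\subset\K(Y)$ satisfies \eqref{ai},
which gives (i).
\end{proof}

We can now answer question \eqref{question}.

\begin{thm}\label{main}
Let $1<p<\infty$ and $p\neq2$. There is a closed subspace $X\subset\ell^p$, and
there is a closed subspace $X\subset c_0$, such that

(i) $X$ fails the A.P.,

(ii) $\K(X)$ is amenable, and even symmetrically amenable,

(iii) $\A(X)$ has no bounded approximate identity, and so is not amenable,

(iv) $\mathfrak A_X$ is a non-zero, symmetrically amenable, radical Banach
algebra.
\end{thm}

\begin{proof}
Let $Y$ be the appropriate space from Corollary \ref{seed}. It has a separable
dual. Apply Theorem \ref{embed} with the given $p$, or with $p=\infty$ in the case
of $c_0$, and with $\Gamma$ countable. The resulting space $X$ is isometric to a
closed subspace of $(\oplus_{\mathbb N}Y)_p$, so it embeds isomorphically into
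$\ell^p$, respectively into $c_0$. This suffices, since (i)--(iv) are invariant
under isomorphisms of $X$.

Property (ii) is part of Theorem \ref{embed}, and (i) holds because $Y$ is
complemented in $X$. A bounded approximate identity of $\A(X)$ would converge to
$I_X$ uniformly on compact sets, contrary to (i). This proves (iii). By (ii) and
(iii) we have $\A(X)\neq\K(X)$. The quotient $\mathfrak A_X$ inherits symmetric
amenability from $\K(X)$, and all its elements are quasi-nilpotent by Lemma
\ref{jsr}.
\end{proof}

The restriction $p\neq2$ in Theorem \ref{main} is necessary, as closed subspaces
of a Hilbert space have the A.P.

\section{Concluding examples and problems}\label{final}

One might still hope that a sufficiently small bound on the approximate diagonal
forces the A.P. For a non-zero algebra this bound is at least $1$. We first show
that even the value $1$ does not suffice, by using an increasing union in place of
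the direct sum.

\begin{ex}\label{one}
Let $1<p<\infty$ and $p\neq2$. There is a separable closed subspace $X$ of an
$L^p$-space which fails the A.P., such that every finite subset of $\K(X)$ has a
symmetric $\varepsilon$-diagonal of norm at most $1$ for every $\varepsilon>0$.
\end{ex}

\begin{proof}
Let $Z_1\in\mathsf B_1$ be the first space in Corollary \ref{seed}. We define
separable spaces $Z_n\in\mathsf B_1$, each isometric to a subspace of an
$L^p$-space, together with operators $J_n:Z_n\to Z_{n+1}$ and
$Q_n:Z_{n+1}\to Z_n$. Write $J_{m,n}:Z_m\to Z_n$ and $Q_{n,m}:Z_n\to Z_m$ for
their composites when $m\le n$. Once $Z_n$ is defined, fix a dense sequence
$(T_{n,i})_i$ in $\K(Z_n)$. Apply Theorem \ref{step} to $Z_n$, to
$\varepsilon=2^{-n}$ and to
\[
\mathcal T_n=\{J_{m,n}T_{m,i}Q_{n,m}:m,i\le n\}.
\]
This gives $Z_{n+1}$, $J_n$, $Q_n$ and a tensor $d_n$ with
$\Vert d_n\Vert\le1$.

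Put $\kappa_n=\prod_{k\ge n}(1+2^{-k})$. For $z\in Z_n$ the numbers
$\Vert J_{n,k}z\Vert$ are non-decreasing in $k$, because the $Q_k$ are
contractions, and they are at most $\kappa_n\Vert z\Vert$. Their limit defines a
norm on the algebraic inductive limit of the $Z_n$. Let $X$ be its completion.
The natural maps $\iota_n:Z_n\to X$ have norm at most $\kappa_n$, and the formula
$P_n\iota_k=Q_{k,n}$ for $k\ge n$ defines contractions $P_n:X\to Z_n$ with
$P_n\iota_n=I$. In particular, $Z_1$ is isomorphic to a complemented subspace of
$X$, and $X$ fails the A.P.

The space $X$ embeds isometrically into an ultraproduct of the $Z_n$, and hence
into an $L^p$-space. So $X$ is reflexive. The projections $\iota_nP_n$ commute,
have increasing ranges and converge pointwise to $I_X$. By reflexivity the union
of the ranges of their adjoints is weakly dense in $X^*$, hence norm dense, so
these projections satisfy \eqref{ai}.

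Consider the homomorphisms $\theta_n:\K(Z_n)\to\K(X)$ given by
$\theta_n(S)=\iota_nSP_n$. By the previous paragraph the operators
$\theta_m(T_{m,i})$ are dense in $\K(X)$. We also have
$\Vert\theta_n\Vert\le\kappa_n$ and $\theta_{n+1}(J_nSQ_n)=\theta_n(S)$. Therefore
$(\theta_{n+1}\otimes\theta_{n+1})d_n$ is a symmetric
$\kappa_{n+1}^22^{-n}$-diagonal for $\{\theta_m(T_{m,i}):m,i\le n\}$, of norm at
most $\kappa_{n+1}^2$. Since $\kappa_n\to1$, we obtain the required tensors on
dividing by $\kappa_{n+1}^2$.
\end{proof}

If $X$ has the A.P., then $\K(X)=\A(X)$ has no closed ideals other than $\{0\}$
and itself. We next observe that in general amenability places no restriction on
the lattice of closed ideals, apart from those already imposed by a bounded
approximate identity.

\begin{prop}\label{lattice}
Let $Y$ and $X$ be as in Theorem \ref{embed}. Then
\[
\mathcal J\mapsto\mathcal J_Y=\{T\in\K(Y):\iota_0TP_0\in\mathcal J\}
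\]
is an order isomorphism from the closed ideals of $\K(X)$ onto the closed ideals
of $\K(Y)$, and it takes $\A(X)$ to $\A(Y)$.
\end{prop}

\begin{proof}
Because of the approximate identities, the closed ideals of $\K(X)$ and $\K(Y)$
are also ideals of $\LL(X)$ and $\LL(Y)$, respectively. Given a closed ideal
$\mathcal I$ of $\K(Y)$, define the closed ideal
\[
\mathcal I^X=\{S\in\K(X):BSA\in\mathcal I\textrm{ for all }A\in\LL(Y,X),\
B\in\LL(X,Y)\}.
\]
Both maps preserve inclusions. The ideal property gives
$\mathcal I\subset(\mathcal I^X)_Y$ and $\mathcal J\subset(\mathcal J_Y)^X$, and
the choice $A=\iota_0$, $B=P_0$ gives $(\mathcal I^X)_Y\subset\mathcal I$.

Let $S\in(\mathcal J_Y)^X$, and let $\Lambda\subset\Gamma$ be finite. Since
$X_\Lambda$ is isomorphic to a finite power of $Y$, we can write
$\iota_\Lambda P_\Lambda$ as a finite sum $\sum_kA_kB_k$, where $A_k\in\LL(Y,X)$
and $B_k\in\LL(X,Y)$. Then
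\[
\iota_\Lambda P_\Lambda S\iota_\Lambda P_\Lambda
=\sum_{k,l}(A_kP_0)(\iota_0B_kSA_lP_0)(\iota_0B_l)\in\mathcal J,
\]
and \eqref{corner} shows that $S\in\mathcal J$. So the two maps are inverse to
each other. Finally, $\iota_0TP_0$ is approximable exactly when $T$ is.
\end{proof}

\begin{ex}
Let $1<q<2<p<\infty$. There is a closed subspace $X\subset\ell^p(\ell^q)$ such
that $\K(X)$ is amenable and $\mathfrak A_X$ has two incomparable closed ideals.
\end{ex}

\begin{proof}
Corollary \ref{seed} gives closed subspaces $Y_1\subset\ell^q$ and
$Y_2\subset\ell^p$ such that $\K(Y_i)$ has a bounded approximate identity and
$\mathfrak A_{Y_i}\neq\{0\}$ for $i=1,2$. Here $Y_1$ has cotype $2$ and $Y_2$ has
type $2$. Tylli and Wirzenius \cite[Theorem 2.6]{TW2} proved that these type and
cotype conditions, together with $\mathfrak A_{Y_i}\neq\{0\}$, yield two
incomparable closed ideals in $\mathfrak A_{Y_1\oplus Y_2}$. Apply Theorem
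\ref{embed} and Proposition \ref{lattice} to $Y=(Y_1\oplus Y_2)_p$.
\end{proof}

We close with two problems that our arguments do not settle.

\begin{qu}
Is there a closed subspace $X\subset\ell^1$ without the A.P. for which $\K(X)$ is
amenable? The proofs in Section \ref{groups} remain valid for $p=1$. However,
Theorems \ref{fact} and \ref{embed} use the pointwise convergence of adjoints in
\eqref{ai}, which fails for the coordinate projections of an infinite
$\ell^1$-sum.
\end{qu}

\begin{qu}
Is $\K(Y)$ itself amenable when $Y$ is one of the spaces of Corollary \ref{seed},
or the reflexive space of Willis \cite{W}? Our method only yields amenability
after passing to a larger space.
\end{qu}

\end{document}
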